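\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\Sg}{\mathcal S}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\jk}{\langle k\rangle}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\title{On the well-posedness of the triple-deck equations in Sobolev spaces}
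\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Consider the unsteady triple-deck equations, with either the subsonic or the supersonic pressure-displacement law. We prove local existence, uniqueness and Lipschitz stability for data of finite Sobolev regularity. We assume that the initial velocity profiles $U$ are increasing, and that $c\int_0^\infty(U-c)^{-2}dy$ stays away from zero for $\Im c>0$. This condition is met by
\begin{itemize}
\item nearly Couette profiles,
\item profiles for which $U''\neq0$ in $(0,\infty)$.
\end{itemize}
If the above function has a zero, the linearized problem has modes whose growth rate is proportional to the wave number. The earlier well-posedness results require analytic data for the nonlinear problem, and Gevrey $3/2$ data for its linearization at a concave flow.
\end{abstract}

\section{Introduction}
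Consider the triple-deck equations for $(x,y)\in\X\times\R_+$, where $\X=\R$ or $\X=\mathbb T$,
\begin{equation}\label{eq:TD}
\begin{cases}
u_t+uu_x+vu_y-u_{yy}=-p_x,\qquad u_x+v_y=0,\qquad p_y=0,\\
u=v=0\ \text{ at }y=0,\qquad u-y\to A(t,x)\ \text{ as }y\to\infty .
\end{cases}
\end{equation}
Both the pressure $p$ and the displacement $A$ are unknown. They are related through
\begin{equation}\label{eq:law}
p=|\pa_x|A\quad\text{(subsonic flow)}\qquad\text{or}\qquad p=-\pa_xA\quad\text{(supersonic flow)}.
\end{equation}
In both cases we write $p_x=\PP A$. The symbol of $\PP$ is $ik|k|$ or $k^2$, and we only use that $|\PP(k)|=k^2$ and $\Re\PP(k)\geq0$.

The system was introduced in \cite{SW,Ne,Me} to describe the interaction of a boundary layer with the outer flow, which Prandtl's equation ignores. It is also the asymptotic model for Tollmien--Schlichting waves \cite{Sm}. Prandtl's equation, in which $p$ is given, is well-posed in Sobolev spaces for monotone data \cite{AWXY,MW}. In \eqref{eq:TD} the term $p_x$ costs two tangential derivatives, in addition to the one lost in $v$.

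The Cauchy problem has been studied in the subsonic case. Iyer and Vicol \cite{IV} proved local well-posedness for data that are analytic in $x$. Dietert and G\'erard-Varet \cite{DG} found shear flows whose linearization has growth rates proportional to the wave number $k$, so that analyticity cannot be dropped for general data. G\'erard-Varet, Iyer and Maekawa \cite{GIM} proved that the linearization at a concave shear flow is well-posed in the Gevrey class $3/2$, by means of resolvent estimates for $\Re\lambda\geq C|k|^{2/3}$. To our knowledge, no well-posedness theorem below analytic regularity is available for the nonlinear problem, and none in Sobolev spaces for its linearization at a general concave flow. Note that strict concavity up to the wall cannot serve as a hypothesis for \eqref{eq:TD}, since $u_{yy}|_{y=0}=p_x$ has zero mean.

In the present work we prove that the nonlinear problem is well-posed in Sobolev spaces for monotone data that satisfy an inviscid stability condition. The data need not be small or concave. Flows with reversal are not covered, and we do not optimize the number of derivatives.

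The main tool is the method used by Almog and Helffer \cite{AH} to study the stability of channel flows at large Reynolds number (see also \cite{CLWZ} for Couette flow). They write the no-slip condition as an integral condition on the vorticity, and satisfy it by adding an Airy wall layer to the solution of a Schr\"odinger problem. By a theorem of Wasow \cite{Wa}, the integral of that layer does not vanish for $\Re\lambda\geq0$. We apply this method with the wave number $k$ in the role of the Reynolds number. It gives a resolvent bound on the whole half-plane $\Re\lambda\geq0$ which gains $7/12$ of a derivative. Any gain larger than $1/2$ allows us to freeze the coefficients on boxes of size $k^{-1/2}$. The interaction law adds waves of time frequency $k^2$, for which there is no gain. We separate them from the rest of the solution by two correctors and a normal form.

Several other ideas are borrowed. The pair (vorticity, displacement) is used in \cite{IV,GIM}, the unknown $\pa_y(q/U')$ comes from \cite{AWXY,MW}, and a heat-equation wall corrector appears in \cite{GMV}. Inviscid dispersion functions for interactive boundary layers are studied in \cite{DDGM,DG}. The passage from a pointwise Penrose condition to Sobolev well-posedness is inspired by \cite{HR}.

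The paper is organized as follows.\\
In Section \ref{s2} we pass to the vorticity and state the main results.\\
Section \ref{s3} concerns the inviscid dispersion function.\\
In Section \ref{s4} we estimate the resolvent of a Schr\"odinger operator on $\R_+$.\\
Section \ref{s5} provides inverse estimates for the no-slip Orr--Sommerfeld operator.\\
In Section \ref{s6} we treat the linearized problem with variable coefficients.\\
Section \ref{s7} contains the proof of the well-posedness theorem.\\
The appendix collects the facts that we need on Airy functions.

\section{Vorticity formulation and main results}\label{s2}
\subsection{Vorticity formulation}
For a function $f$ of $y$ set
\[
q[f]=\int_0^yf,\qquad \phi[f]=\int_0^yq[f],\qquad a[f]=\int_0^\infty f,\qquad I[f]=\int_0^\infty yf\,dy .
\]
We have
\begin{equation}\label{eq:phi}
|\phi[f](y)|\leq y\|f\|_{L^1},\qquad \phi[f](y)=y\,a[f]-\int_0^\infty\min(y,y')f(y')\,dy'.
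\end{equation}
Let $\omega=u_y-1$. Then $u=y+q[\omega]$, $v=-\phi[\omega]_x$ and $A=a[\omega]$. The momentum equation holds if and only if its $y$-derivative holds and it holds at $y=0$. Hence \eqref{eq:TD}--\eqref{eq:law} is equivalent to
\begin{equation}\label{eq:vort}
\omega_t+\NN(\omega)-\omega_{yy}=0,\qquad \omega_y|_{y=0}=\PP a[\omega],
\end{equation}
where
\[
\NN(\omega)=y\omega_x+Q(\omega,\omega),\qquad Q(f,g)=q[f]g_x-\phi[f]_x\,g_y .
\]
If $b=y+q[\omega_b]$, then $bw_x-b_{yy}\phi[w]_x=\pa_y(b\,q[w]_x-b_y\phi[w]_x)$. For decaying $w$ and $\omega_b$ it follows from \eqref{eq:phi} that
\begin{equation}\label{eq:mass}
\int_0^\infty\big(bw_x-b_{yy}\phi[w]_x\big)dy=a[\omega_b]\,a[w]_x+I[w]_x .
\end{equation}
In particular $a[\NN(\omega)]=AA_x+I[\omega]_x$.

\subsection{Function spaces}
Let $\jy=(1+y^2)^{1/2}$ and $D=-i\pa_x$. For functions of $y$, of $(x,y)$, and of $(t,x,y)$, respectively, we write
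\begin{gather*}
|f|_m=\|\jy^mf\|_{L^2(\R_+)},\qquad
[f]_{n,j}=\sum_{i\leq j}\|\jy^n\langle D\rangle^n\pa_y^if\|_{L^2(\X\times\R_+)},\\
\|f\|_{s,m}=\|\jy^m\langle D\rangle^sf\|_{L^2((0,T)\times\X\times\R_+)} .
\end{gather*}
For functions of $(t,x)$, $\|\cdot\|_s$ is the norm of $L^2(0,T;H^s(\X))$. By H\"older's inequality, $\|f\|_{s,m}$ is log-convex in $(s,m)$. Throughout, $T\leq1$.

We look for solutions in the class $\mathcal W_T$ of all $\omega$ for which
\[
\sup_{0\le t\le T}\big([\omega]_{5,3}+[\omega_t]_{5,1}\big)<\infty
\quad\text{and}\quad \|\omega\|_{0,L}+\|\omega_y\|_{0,L}<\infty\ \text{ for all }L .
\]
By interpolation, $\|\omega\|_{4,L}+\|\omega_y\|_{4,L}$ is then finite for all $L$.

\subsection{Main results}
For $r>1$, let $\Sg_r$ be the set of real profiles $U$ on $\R_+$ such that
\[
U(0)=0,\qquad U'\geq1/r,\qquad \sum_{j\leq3}|\pa_y^j(U'-1)|_5\leq r .
\]
Define
\begin{equation}\label{eq:D}
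\D_U(c)=-c\int_0^\infty\frac{dy}{(U(y)-c)^2},\qquad \Im c>0,
\end{equation}
and let $\Sg_r^*$ be the set of $U\in\Sg_r$ for which $|\D_U(c)|\geq1/r$ whenever $\Im c>0$.

\begin{assumption}\label{ass}
For some $r>1$, the initial velocity $u_0=y+q[\omega_0]$ satisfies $u_0(x,\cdot)\in\Sg_r^*$ for all $x\in\X$. Moreover, $\pa_y\omega_0|_{y=0}=\PP a[\omega_0]$.
\end{assumption}

\begin{theorem}\label{thm:main}
Let $s\geq22$ be an integer. Suppose that $\jy^L\omega_0\in H^{s+3}_xH^3_y$ for all $L$, and that Assumption \ref{ass} holds. Then the following is true for both laws in \eqref{eq:law}.
\begin{enumerate}
\item There exist $T>0$ and a unique solution $\omega\in\mathcal W_T$ of \eqref{eq:vort} with $\omega(0)=\omega_0$. It satisfies
\[
\sup_{0\le t\le T}\|A(t)\|_{H^{s+1/2}}+\|\omega\|_{s,3}+\|y\omega_y\|_{s,3}<\infty .
\]
The time $T$ depends only on $r$ and on a bound for $\|\jy^{L_0}\omega_0\|_{H^{25}_xH^3_y}$, where $L_0$ is an absolute constant. In particular it does not depend on $s$.
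\item If $\tilde\omega_0$ satisfies the same hypotheses with the same bounds, then
\[
\sup_{0\le t\le T}\big(\|A-\tilde A\|_{H^{5/2}}+\|\omega-\tilde\omega\|_{L^2}\big)\leq C\|\jy^{L_0}(\omega_0-\tilde\omega_0)\|_{H^4_xH^2_y}.
\]
\end{enumerate}
\end{theorem}

The next result shows that the condition on $\D_U$ is the right one, apart from the borderline case of real zeros. The instability that it describes is of the type found in \cite{DG}. We include it because it follows at once from our estimates.

\begin{proposition}\label{prop:unstable}
Let $U\in\Sg_r$ and suppose that $\D_U(c_0)=0$ with $\Im c_0>0$. Then, for all large $k$, the linearization of \eqref{eq:vort} at $U$ has a nontrivial solution $e^{\lambda_kt+ikx}w_k(y)$, and $\Re\lambda_k/k\to\Im c_0$.
\end{proposition}

\begin{remark}\label{rem:data}
By Lemma \ref{lem:D} below, the stability condition is open, and it holds for nearly Couette profiles and for strictly concave or convex ones. As an example of large data on $\X=\R$, take $0\leq\rho\in C_0^\infty(\R)$ and $\theta\in C_0^\infty([0,\infty))$ with $\theta'(0)=1$ and $a[\theta]=0$. Then
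\[
\omega_0=\rho(\delta x)e^{-y^2}+\tfrac{\sqrt\pi}{2}\,\PP\big(\rho(\delta\,\cdot)\big)\,\theta(y)
\]
satisfies Assumption \ref{ass} for small $\delta>0$. One may add to it any small perturbation in $H^{25}_xH^3_y$ which is supported in a fixed strip away from the wall and has zero integral in $y$.
\end{remark}

Unless otherwise stated, constants in Sections \ref{s3}--\ref{s6} depend only on $r$.

\section{The inviscid dispersion function}\label{s3}
For $U\in\Sg_r$ set $J=U'(0)$ and $\beta=(1/U')'$, so that $a[\beta]=1-1/J$.

\begin{lemma}\label{lem:D}
Let $U\in\Sg_r$ and $\hat B(\tau)=\int_0^\infty U\beta e^{-i\tau U}dy$. Then $\|\langle\tau\rangle\hat B\|_{L^2(\R)}\leq C$ and
\begin{equation}\label{eq:Drep}
\D_U(c)=1-\int_0^\infty\frac{U\beta}{U-c}\,dy=1-i\int_0^\infty e^{ic\tau}\hat B(\tau)\,d\tau .
\end{equation}
In particular $\D_U$ extends continuously to $\Im c\geq0$ and tends to $1$ at infinity. Furthermore:
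\begin{enumerate}
\item $\sup_c|\D_U-\D_V|\leq C\big(|U'-V'|_1+|U''-V''|_1\big)^{1/2}$ for $U,V\in\Sg_r$;
\item $\D_U\equiv1$ for $U=y$, and $\inf|\D_U|>0$ if $U''\neq0$ in $(0,\infty)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Integration by parts gives $\int_0^\infty(U-c)^{-2}dy=-1/(Jc)+\int_0^\infty\beta(U-c)^{-1}dy$, and \eqref{eq:Drep} follows. The function $\hat B$ is the Fourier transform of $B_U(\xi)=\xi\,(\beta/U')(U^{-1}(\xi))$, extended by zero to $\xi<0$. Since $B_U(0)=0$, this function is bounded in $H^1(\R)$.

We have $\|U^{-1}-V^{-1}\|_\infty\leq C|U'-V'|_1$, and hence
\[
\|B_U-B_V\|_{L^2}\leq C\big(|U'-V'|_1+|U''-V''|_1\big).
\]
The first statement now follows from $\|\hat f\|_{L^1}\leq C\|f\|_{L^2}^{1/2}\|f\|_{H^1}^{1/2}$.

If $U''\neq0$, then $B_U$ has a strict sign on $(0,\infty)$. As $\D_U=1-\int B_U(\xi)(\xi-c)^{-1}d\xi$, we get $\Im\D_U(c)\neq0$ both for $\Im c>0$ and for $c>0$. Finally $\D_U(c)>0$ for $c<0$ by \eqref{eq:D}, and $\D_U(0)=1/J$.
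\end{proof}

\section{A Schr\"odinger operator on $\R_+$ and its resolvent}\label{s4}
In this section $U\in\Sg_r$, $k\geq k_0(r)$ is large, and $\mu=\Re\lambda\geq0$. Set
\[
c=i\lambda/k,\qquad \Lambda=k^{2/3}+|\lambda|,\qquad \Theta(y)=k^{2/3}+|\lambda+ikU(y)| .
\]
Since $U'\geq1/r$,
\begin{equation}\label{eq:Theta}
\|\Theta^{-1}\|_{L^2}\leq C\big(k(k^{2/3}+\mu)\big)^{-1/2}\leq Ck^{-5/6},\qquad \|\Theta^{-2}\|_{L^2}\leq Ck^{-3/2}.
\end{equation}
Let
\[
\A=-\frac{d^2}{dy^2}+\lambda+ikU .
\]
We write $\A^{-1}$ for the inverse of its Neumann realization, whose domain is $\{h\in H^2\,|\,yh\in L^2,\ h'(0)=0\}$. This realization is maximal accretive, with compact resolvent.

\subsection{The Neumann problem}
The following lemma is the half-line analogue of estimates in \cite[Section 5]{AH}.

\begin{lemma}\label{lem:A}
The inverse $\A^{-1}$ exists, and $h=\A^{-1}g$ satisfies
\begin{gather}
|\Theta h|_m+k^{1/3}|h'|_m\leq C|g|_m\qquad(|m|\leq3),\label{eq:A1}\\
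\|\jy h\|_{L^1}\leq Ck^{-5/6}|g|_3,\qquad \Lambda\|h\|_{L^1}\leq Ck^{1/6}|g|_3,\label{eq:A2}\\
|h|_3\leq Ck^{-5/6}\|\jy^3g\|_\infty .\label{eq:A3}
\end{gather}
If $\mu\geq k$, the factor $k^{1/6}$ in \eqref{eq:A2} may be omitted.
\end{lemma}
\begin{proof}
Let $V=U-\Re c$, so that $\lambda+ikU=\mu+ikV$. Taking the inner product of $\A h=g$ with $h$ and with $Vh$ gives
\[
|h'|_0^2+\mu|h|_0^2\leq|g|_0|h|_0,\qquad k|Vh|_0^2\leq|g|_0|Vh|_0+C|h|_0|h'|_0 .
\]
The set $\{|V|\leq k^{-1/3}\}$ is an interval of length at most $2rk^{-1/3}$, and hence
\[
|h|_0\leq C\big(k^{1/3}|Vh|_0+k^{-1/3}|h'|_0\big).
\]
Thus $X=k^{2/3}|h|_0$ satisfies $X\leq C(|g|_0+X^{3/4}|g|_0^{1/4}+X^{1/2}|g|_0^{1/2})$. This proves injectivity, hence invertibility, and \eqref{eq:A1} for $m=0$. For other $m$ we apply this case to $\jy^mh$, after approximating the weight by bounded ones. The Neumann condition is preserved, and the commutator is bounded by $C(|h|_m+|h'|_m)$, which is absorbed for large $k$.

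The first bound in \eqref{eq:A2} follows from \eqref{eq:A1} and \eqref{eq:Theta}. As $\Lambda\leq\Theta+Cky$, we have
\[
\Lambda\|h\|_{L^1}\leq C|\Theta h|_1\big(1+k\|\Theta^{-1}\|_{L^2}\big).
\]
This gives the second bound and its improvement for $\mu\geq k$. Finally, $\A^{-1}$ is equal to its transpose. By duality, \eqref{eq:A1} with $m=-3$ gives $|h|_3\leq C|g/\Theta|_3$, and \eqref{eq:A3} follows.
\end{proof}

\subsection{The wall layer}
Let $W_0$ be the decaying solution of $-W_0''+(\lambda+ikJy)W_0=0$ with $W_0'(0)=-1$. Set
\[
W=W_0-\A^{-1}\big(ik(U-Jy)W_0\big),\qquad z=\A^{-1}\beta,\qquad H=z+W/J,\qquad \M=a[H].
\]
Then
\begin{equation}\label{eq:H}
\A H=\beta,\qquad H'(0)=-1/J .
\end{equation}
By Lemma \ref{lem:airy}, $|k(U-Jy)W_0|_3\leq Ck\Lambda^{-7/4}$. Since $k^{2/3}\leq\Lambda$, Lemmas \ref{lem:airy} and \ref{lem:A} yield
\begin{gather}
|W|_3\leq C\Lambda^{-3/4},\qquad |W'|_3\leq C\Lambda^{-1/4},\qquad \|yW\|_{L^1}+|a[W]-a[W_0]|\leq C\Lambda^{-3/2},\label{eq:W}\\
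|z|_3+\|z\|_{L^1}\leq Ck^{-5/6},\qquad |z'|_3\leq Ck^{-1/3},\qquad |z(0)|\leq Ck^{-7/12}.\label{eq:z}
\end{gather}

\begin{proposition}\label{prop:M}
For $U\in\Sg_r$ we have
\begin{equation}\label{eq:MD}
\lambda\M=\D_U(c)+\OO\big(k\Lambda^{-3/2}+k^{-1/6}\big).
\end{equation}
If $U\in\Sg_r^*$ and $k_0$ is large enough, then $|\M|\geq1/(C\Lambda)$.
\end{proposition}
\begin{proof}
{\em Step 1: We prove \eqref{eq:MD}.} Integrating \eqref{eq:H} over $\R_+$ and using \eqref{eq:W} gives
\[
\lambda\M=1-ik\int_0^\infty UH\,dy=1-ik\int_0^\infty Uz\,d y+\OO(k\Lambda^{-3/2}).
\]
Let $y_c$ be given by $U(y_c)=\max(\Re c,0)$, and let $J_c=U'(y_c)$. Define
\[
\chi(y)=S(U(y)),\qquad S(\xi)=\int_0^\infty e^{-(\lambda+ik\xi)t-k^2J_c^2t^3/3}\,dt .
\]
Then $-J_c^2S''+(\lambda+ik\xi)S=1$, and integration by parts shows that $|S^{(j)}(U)|\leq Ck^j\Theta^{-1-j}$ for $j\leq2$. Moreover $|U'-J_c|\leq C|y-y_c|\leq C\Theta/k$. Hence
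\[
\A\chi-1=(J_c^2-U'^2)S''(U)-U''S'(U)=\OO(k\Theta^{-2}),
\]
and therefore $\A(U\chi)-U=\OO(\jy k\Theta^{-2}+\Theta^{-1})$. By Green's formula, \eqref{eq:Theta} and \eqref{eq:z},
\[
\int_0^\infty\beta U\chi\,dy=\int_0^\infty z\,\A(U\chi)\,dy-Jz(0)\chi(0)=\int_0^\infty Uz\,dy+\OO(k^{-5/4}).
\]
On the other hand, with $\tau=kt$,
\[
ik\int_0^\infty\beta U\chi\,dy=i\int_0^\infty e^{ic\tau-J_c^2\tau^3/(3k)}\hat B(\tau)\,d\tau .
\]
By Lemma \ref{lem:D}, this differs from $1-\D_U(c)$ by at most $C\int_0^\infty\min(1,\tau^3/k)|\hat B|\,d\tau\leq Ck^{-1/6}$.

{\em Step 2: We prove the lower bound.} By \eqref{eq:MD} there exists $R=R(r)$ such that $|\lambda\M|\geq1/(2r)$ whenever $|\lambda|\geq Rk^{2/3}$. If $|\lambda|\leq Rk^{2/3}$, then $\M=a[W_0]/J+\OO(k^{-5/6})$ by \eqref{eq:W} and \eqref{eq:z}, while $|a[W_0]|\geq k^{-2/3}/C$ by Lemma \ref{lem:airy}.
\end{proof}

\section{The no-slip Orr--Sommerfeld operator}\label{s5}
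Let
\[
\B_{\lambda,k}w=-w''+(\lambda+ikU)w-ikU''\phi[w],
\]
and let $\mathcal V=\{w\,|\,\jy^3w\in H^2,\ \jy^4w\in L^2\}$. The no-slip condition is built into the definition of $\phi[w]$. At large $k$ the displacement is small except when $|\lambda|\sim k^2$. We therefore first study $\B_{\lambda,k}$ under the integral condition $a[w]=0$, with no condition at $y=0$.

\subsection{Reduction to the Schr\"odinger operator}
Let $w\in\mathcal V$, $F=\B_{\lambda,k}w$ and $q=q[w]$. Integration from $0$ to $y$ gives
\[
-w'+w'(0)+(\lambda+ikU)q-ikU'\phi[w]=q[F].
\]
We divide by $U'$ and differentiate. Set
\[
h=(q/U')'=w/U'+\beta q,\qquad \pi=Jh'(0)=w'(0)+2J\beta(0)w(0).
\]
As $w'/U'=h'-2\beta w-\beta'q$, we obtain $\A h=g-\pi\beta$, where
\begin{equation}\label{eq:g}
g=(q[F]/U')'-(2\beta w+\beta'q)'+2J\beta(0)w(0)\beta .
\end{equation}
Consequently, by \eqref{eq:H},
\begin{equation}\label{eq:h}
h=\A^{-1}g-\pi H,\qquad a[w]=a[h]=a[\A^{-1}g]-\pi\M .
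\end{equation}
Since $w=U'h+U''q[h]$, we also have
\begin{equation}\label{eq:equiv}
|g|_3\leq C\big(|F|_3+|w|_3+|w'|_3\big),\qquad |w|_3\leq C|h|_3,\qquad |w'|_3\leq C\big(|h|_3+|h'|_3\big).
\end{equation}

\subsection{Inverse estimates}
\begin{proposition}\label{prop:OS}
Let $U\in\Sg_r^*$, $|k|\geq k_0$ and $\mu=\Re\lambda\geq0$. Then $\B_{\lambda,k}$ is an isomorphism from $\{w\in\mathcal V\,|\,a[w]=0\}$ onto $\jy^{-3}L^2$. If $F=\B_{\lambda,k}w$, then
\begin{equation}\label{eq:OS}
|k|^{7/12}|w|_3+|k|^{1/12}|w'|_3\leq C|F|_3,\qquad \mu|w|_3\leq C\big(|k|^{5/12}+\mu^{1/4}\big)|F|_3 .
\end{equation}
\end{proposition}
\begin{proof}
By complex conjugation we may assume that $k>0$. From \eqref{eq:h}, Proposition \ref{prop:M} and \eqref{eq:A2},
\[
|\pi|\leq C\min\big(k^{1/6},\Lambda k^{-5/6}\big)|g|_3 .
\]
In particular $|\pi|\Lambda^{-3/4}\leq Ck^{-7/12}|g|_3$ and $|\pi|\Lambda^{-1/4}\leq Ck^{-1/12}|g|_3$, the worst case being $\Lambda=k$. By \eqref{eq:h}, \eqref{eq:A1}, \eqref{eq:W} and \eqref{eq:z},
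\[
k^{7/12}|h|_3+k^{1/12}|h'|_3\leq C|g|_3 .
\]
For large $k$, \eqref{eq:equiv} now gives $|g|_3\leq C|F|_3$ and the first bound in \eqref{eq:OS}.

The second bound follows from the first when $\mu\leq k$. If $\mu\geq k$, then $|\pi|\leq C|g|_3$ by Lemma \ref{lem:A}. Since $\Theta\geq\mu$, we get $|h|_3\leq C(\mu^{-1}+\Lambda^{-3/4})|g|_3\leq C\mu^{-3/4}|F|_3$.

Finally, $\A:\mathcal V\to\jy^{-3}L^2$ is onto and its kernel is spanned by $W$. Its restriction to a closed hyperplane therefore has index zero. The map $w\mapsto U''\phi[w]$ is compact, so injectivity implies surjectivity.
\end{proof}

For $\kappa\geq0$ let
\[
\LL_Uw=w_t+\kappa D^2w-w_{yy}+Uw_x-U''\phi[w]_x .
\]

\begin{corollary}\label{cor:time}
Let $U\in\Sg_r^*$, $K\geq4k_0$ and $\kappa K^{1/3}\leq2$. Let $w$ be defined for $t<T$ and vanish for $t<0$. Suppose that $\|w\|_{0,4}<\infty$, that $a[w]=0$, and that the spectrum of $w$ in $x$ lies in $K/4\leq|k|\leq4K$. Then
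\[
\mathcal G_K(w):=\big(K^{7/12}+\kappa K^{19/12}\big)\|w\|_{0,3}+K^{1/12}\|w_y\|_{0,3}\leq C\|\LL_Uw\|_{0,3},
\]
where $\LL_Uw$ is taken in the sense of distributions on $t<T$.
\end{corollary}
\begin{proof}
Mollify $w$ in time with a kernel supported in $t>0$. Then $w_t$ is square integrable with weight $\jy^3$, and by the equation so is $w_{yy}$. Extend $w$ beyond $T$ by reflection and a cutoff. After Fourier and Laplace transforms,
\[
\hat w=\B_{\lambda+\kappa k^2,k}^{-1}\,\widehat{\LL_Uw}.
\]
This multiplier is holomorphic and bounded in $\Re\lambda\geq0$. By the Paley--Wiener theorem, the values of $w$ for $t<T$ do not change if $\LL_Uw$ is replaced by zero for $t>T$. We now apply Plancherel's theorem on $\Re\lambda=0$ and \eqref{eq:OS} with $\mu=\kappa k^2\leq CK^{5/3}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:unstable}}
We look for $w$ such that $\B_{\lambda,k}w=0$ and $w'(0)=1=\PP(k)a[w]$. Let $\lambda=-ikc$, with $c$ in a small closed disk around $c_0$, so that $\Lambda$ is comparable to $k$.

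Consider $h=\A^{-1}g-\pi H$ as an equation for $h$, where $w=U'h+U''q[h]$, $\pi=1+2J\beta(0)w(0)$, and $g$ is given by \eqref{eq:g} with $F=0$. In the norm $|h|_3+|h'|_3$, the right-hand side is an affine map whose linear part and constant term are $\OO(k^{-1/4})$. Hence there is a unique solution. It is holomorphic in $c$, and $|g|_3+|\pi-1|=\OO(k^{-1/4})$.

The corresponding $w$ satisfies $w'(0)=1$. Comparing with \eqref{eq:g}, we see that $F=\B_{\lambda,k}w$ satisfies $(q[F]/U')'=0$, and so $F=0$. By \eqref{eq:h}, \eqref{eq:A2} and \eqref{eq:MD},
\[
\frac{\lambda}{\PP(k)}-\lambda a[w]=\D_U(c)+\OO(k^{-1/12}).
\]
By Rouch\'e's theorem the left-hand side has a zero $c_k$ which tends to $c_0$. \qed

\section{The linearized problem with variable coefficients}\label{s6}
Let $\mathcal C_r$ be the set of flows $b=y+q[\omega_b]$ on $[0,T]\times\X\times\R_+$ such that
\[
b(t,x,\cdot)\in\Sg_r^*\ \text{ for all }(t,x),\qquad \sup_t\big([\omega_b]_{5,3}+[\pa_t\omega_b]_{5,1}\big)\leq r .
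\]
We write $A_b=a[\omega_b]$. In order to construct solutions later, we include a regularization. For $N\in[1,\infty]$ let $\Pi$ be the Fourier projection on $|k|\leq N$, and let $\kappa=N^{-1/3}$. Thus $\Pi$ is the identity and $\kappa=0$ when $N=\infty$. Set
\[
\LL w=w_t+\kappa D^2w-w_{yy}+\Pi\big(bw_x-b_{yy}\phi[w]_x\big).
\]
All estimates in this section are uniform in $N$ and $T$.

\subsection{The case of zero displacement}
Let $\Delta_K$, with $K$ dyadic, be a smooth Littlewood--Paley block in $x$, supported in $K/2\leq|k|\leq2K$.

\begin{proposition}\label{prop:PDT}
Let $b\in\mathcal C_r$. Suppose that $w=\Pi w$ vanishes for $t<0$, that $a[w]=0$, and that $\LL w=F$ for $t<T$. There exists $K_0=K_0(r)$ such that, for $K\geq K_0$,
\[
K^{7/12}\|\Delta_Kw\|_{0,3}+K^{1/12}\|\Delta_Kw_y\|_{0,3}\leq C\big(\|F\|_{0,3}+\|w\|_{0,3}+\|yw\|_{1/2,3}\big).
\]
\end{proposition}
\begin{proof}
Let $w_K=\Delta_Kw$ and $\phi_K=\phi[w_K]$. Since $a[w]=0$, \eqref{eq:phi} gives $\|\phi[w]\|_{L^\infty_y}\leq C|w|_3$, and similarly for $w_K$. Recall that $\|[\Delta_K,\psi]\pa_x\|_{L^2\to L^2}\leq C\|\psi_x\|_\infty$. Applying this with $\psi=b-y$ and $\psi=\jy^5b_{yy}$, we obtain
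\begin{equation}\label{eq:block}
\LL w_K=F_K,\qquad \|F_K\|_{0,3}\leq C\big(\|F\|_{0,3}+\|w\|_{0,3}\big).
\end{equation}

{\em Case 1: $K\leq N/2$.} Here $\Delta_K\Pi=\Delta_K$, so \eqref{eq:block} holds with $\Pi$ removed from $\LL$. Let $\varrho=K^{-1/2}$. Choose a real function $\theta$ on $\X$, with spectrum in $|k|\leq1/\varrho$, such that
\[
\|\theta\|_{L^2}=1,\qquad \big\||x|^j\theta^{(i)}\big\|_{L^2}\leq C\varrho^{j-i}\quad(i,j\leq2).
\]
A dilated Schwartz function, periodized if $\X=\mathbb T$, has these properties. Let $\zeta\in C_0^\infty(\R)$ satisfy $\|\zeta\|_{L^2}=1$. Extend $b$ to $t\in\R$ by its values at $t=0$ and $t=T$. For $(t_0,x_0)\in\R\times\X$ set
\[
\chi=\varrho^{-1/2}\zeta\big((t-t_0)/\varrho\big)\theta(x-x_0),\qquad U=b(t_0,x_0,\cdot),\qquad d=|t-t_0|+|x-x_0| .
\]
A direct computation gives
\begin{align*}
\LL_U(\chi w_K)={}&\chi F_K+\chi_tw_K+\chi_x(Uw_K-U''\phi_K)-\kappa(2\chi_x\pa_xw_K+\chi_{xx}w_K)\\
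&+\chi\big((U-b)\pa_xw_K-(U''-b_{yy})\pa_x\phi_K\big).
\end{align*}
We have $|U|\leq Cy$ and $\|U-b\|_{L^\infty_y}+|U''-b_{yy}|_3\leq Cd$. For fixed $(t,x)$, the norms in $L^2(dt_0dx_0)$ of $\chi$, $d\chi$, $\nabla_{t,x}\chi$ and $\chi_{xx}$ are, respectively, $1$, $\OO(\varrho)$, $\OO(\varrho^{-1})$ and $\OO(\varrho^{-2})$.

We apply Corollary \ref{cor:time} to $\chi w_K$ and take the norm in $L^2(dt_0dx_0)$. This yields
\[
\mathcal G_K(w_K)\leq C\Big(\|F_K\|_{0,3}+K^{1/2}\|yw_K\|_{0,3}+\big(K^{1/2}+\kappa K^{3/2}\big)\|w_K\|_{0,3}\Big).
\]
The last term is at most $CK^{-1/12}\mathcal G_K(w_K)$, and is absorbed for large $K$.

{\em Case 2: $N/2<K\leq2N$.} Take $U=y$. By \eqref{eq:block}, $\|\LL_Uw_K\|_{0,3}\leq\|F_K\|_{0,3}+CK\|w_K\|_{0,3}$. Now $\kappa K^{19/12}\geq K^{5/4}/2$, so the last term is again absorbed in Corollary \ref{cor:time}.

For $K>2N$ we have $w_K=0$.
\end{proof}

\subsection{The interaction law}
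We now consider the full linear problem
\begin{equation}\label{eq:lin}
\LL w=\Pi F,\qquad w=\Pi w,\qquad w_y|_{y=0}=\PP a[w],\qquad w|_{t=0}=0 .
\end{equation}
We call $w$ regular if $w$, $w_t$ and $w_{yy}$ have finite norm $\|\cdot\|_{3,5}$, and $\|w\|_{2,L}+\|w_y\|_{2,L}<\infty$ for all $L$. Set
\[
E(w)=\sup_{0\le t\le T}\|a[w]\|_{H^{1/2}}+\|w\|_{0,3}+\|yw_y\|_{0,3}.
\]

\begin{proposition}\label{prop:lin}
For every $s\geq0$ there exists $L$ with the following property. For all $r>1$ and $\ve>0$ there exists $C_\ve$ such that, if $b\in\mathcal C_r$ and $w$ is a regular solution of \eqref{eq:lin}, then
\[
E(w)\leq\ve\|F\|_{0,3}+C_\ve\mathcal R,
\]
where
\[
\mathcal R=\|a[F]\|_{1/2}+\|a[w]\|_{1/2}+\|w\|_{-s,L}+\|w_y\|_{-s,L}.
\]
\end{proposition}
\begin{proof}
Write $a=a[w]$, $I=I[w]$ and $\pa_*=\pa_t+\kappa D^2$. Integrating \eqref{eq:lin} against $1$ and against $y$, and using \eqref{eq:mass}, we obtain
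\begin{align}
g:=(\pa_*+\PP)a&=\Pi a[F]-\Pi(A_ba_x)-I_x,\label{eq:a}\\
\sigma:=\pa_*I&=w|_{y=0}+\Pi I[F]-\Pi I\big[bw_x-b_{yy}\phi[w]_x\big].\label{eq:I}
\end{align}
Set
\begin{align*}
X_1&=\sup_t\|a\|_{H^{1/2}}+\|g\|_{-1/2},\\
X_2&=\|yw\|_{1/2,3}+\|y^2w_y\|_{0,3},\\
X_3&=\|w\|_{0,3}+\|yw_y\|_{0,0}+\|w|_{y=0}\|_{-1/2},
\end{align*}
and $Y=\|F\|_{0,3}+X_1+X_2+X_3$. Since $E(w)\leq C(X_1+X_2+X_3)$, it is enough to prove that, for every $\ve>0$,
\begin{equation}\label{eq:goal}
X_j\leq\ve Y+C_\ve\mathcal R,\qquad j=1,2,3 .
\end{equation}

{\em Step 1: The bulk corrector.} Let
\[
\mathsf n=-\pa_x(1+\PP)^{-1},\qquad \eta=\mathsf na,\qquad w_C=\Pi(yb_{yy}\eta).
\]
The operator $\mathsf n$ has order $-1$ and satisfies $-\PP\mathsf n=\pa_x+\mathsf n$. Hence
\[
\pa_*\eta=a_x+\eta+\mathsf ng,\qquad \sup_t\|\eta\|_{H^{3/2}}+\|\pa_*\eta-a_x\|_{1/2}\leq CX_1 .
\]
Using the bounds that define $\mathcal C_r$, we conclude that
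\begin{equation}\label{eq:wC}
\|w_C\|_{1,4}+\|\pa_yw_C\|_{1,4}+\|\LL w_C-\Pi(yb_{yy}a_x)\|_{0,3}\leq CX_1 .
\end{equation}
Note that $w_C$ vanishes at $y=0$ and at $t=0$, and that $a[w_C]=-\Pi(A_b\eta)$. Let $\tilde a=a+\Pi(A_b\eta)$. Then
\begin{equation}\label{eq:atilde}
\sup_t\|\tilde a\|_{H^{1/2}}+\|(\pa_*+\PP)\tilde a\|_{-1/2}+\|\tilde a-a\|_1\leq CX_1 .
\end{equation}

{\em Step 2: The wall corrector.} Extend $\tilde a$ by zero to $t<0$, and by solving $(\pa_*+\PP)\tilde a=0$ to $t>T$. Its $H^{1/2}$ norm does not increase after $T$. Let $\hat a(\lambda,k)$ be its Laplace--Fourier transform on $\Re\lambda=1$, and let $\nu=\lambda+\kappa k^2$, so that $|\nu|\geq1$. By \eqref{eq:atilde}, the function
\[
\alpha=\big(\jk^{1/2}+\jk^{-1/2}|\nu+\PP(k)|\big)|\hat a|
\]
has $L^2$ norm at most $CX_1$. We claim that
\begin{equation}\label{eq:symbol}
\big(|\nu|^{1/4}+\jk|\nu|^{-1/4}+\jk^{-1/2}|\nu|^{1/2}\big)|\hat a|\leq C\alpha .
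\end{equation}
If $k^2/2\leq|\nu|\leq2\jk^2$, each of the three terms in brackets is at most $C\jk^{1/2}$. Otherwise $|\nu+\PP(k)|\geq(|\nu|+\jk^2)/C$, and \eqref{eq:symbol} follows from the second term in $\alpha$.

Define $w_B$ by
\[
\hat w_B=\hat a\,\sqrt\nu\,e^{-\sqrt\nu\,y}.
\]
It vanishes for $t<0$ by the Paley--Wiener theorem. It satisfies $(\pa_*-\pa_y^2)w_B=0$ and $a[w_B]=\tilde a$, and the transform of $\phi[w_B]-y\tilde a$ is $-\hat a\,\nu^{-1/2}(1-e^{-\sqrt\nu y})$. As $\Re\sqrt\nu\geq|\nu|^{1/2}/\sqrt2$, \eqref{eq:symbol} gives
\begin{multline}\label{eq:wB}
\|w_B\|_{0,4}+\|y\pa_yw_B\|_{0,3}+\|w_B|_{y=0}\|_{-1/2}\\
+\|yw_B\|_{1,3}+\|y^2\pa_yw_B\|_{1,3}+\|\phi[w_B]-y\tilde a\|_{1,-1}\leq CX_1 .
\end{multline}
Since $|b|\leq Cy$, it follows from \eqref{eq:atilde} and \eqref{eq:wB} that
\begin{equation}\label{eq:LwB}
\|\LL w_B+\Pi(yb_{yy}a_x)\|_{0,3}\leq CX_1 .
\end{equation}

{\em Step 3: We estimate $X_2$ and $X_3$.} Let $w_0=w-w_B-w_C$. Then $a[w_0]=0$. The terms containing $a_x$ in \eqref{eq:wC} and \eqref{eq:LwB} cancel, so that
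\[
\|\LL w_0\|_{0,3}+\|w_0\|_{0,3}+\|yw_0\|_{1/2,3}\leq CY .
\]
Proposition \ref{prop:PDT} then yields
\begin{equation}\label{eq:w0}
K^{7/12}\|\Delta_Kw_0\|_{0,3}+K^{1/12}\|\Delta_K\pa_yw_0\|_{0,3}\leq CY,\qquad K\geq K_0 .
\end{equation}
Let $\delta=1/24$. We bound the frequencies of $w$ below $K_0$ by $\mathcal R$, and the others by \eqref{eq:wC}, \eqref{eq:wB} and \eqref{eq:w0}. This gives
\[
\|yw\|_{1/2+\delta,2}+\|y^2w_y\|_{\delta,0}\leq C(Y+\mathcal R).
\]
Next we trade derivatives for weights. For $L_1=L_1(s)$ large enough,
\[
\jy^3\leq\ve\jk^\delta+C_\ve\jk^{-s-1}\jy^{L_1},
\]
as one sees by distinguishing whether or not $\jy^3\leq\ve\jk^\delta$. Taking $L=L_1+2$, we obtain \eqref{eq:goal} for $j=2$.

To estimate $X_3$ we split $w$ at a large frequency $K_1$ instead of $K_0$, and use $|f(0)|^2\leq2|f|_0|f'|_0$ for the trace of $w_0$ and of the low frequencies. We obtain
\begin{equation}\label{eq:X3}
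X_3\leq CX_1+CK_1^{-1/12}Y+C(K_1)\mathcal R .
\end{equation}

{\em Step 4: We estimate $X_1$.} The term $I_x$ in \eqref{eq:a} loses a derivative, and we remove it by a normal form. Let $\check a=a-\mathsf nI$. By \eqref{eq:a}, \eqref{eq:I} and the identity $-\PP\mathsf n=\pa_x+\mathsf n$,
\[
(\pa_*+\PP)\check a+\Pi(A_b\check a_x)=\Pi a[F]-\Pi(A_b\,\mathsf nI_x)+\mathsf nI-\mathsf n\sigma .
\]
We have $\|I\|_{1/2}\leq CX_2$. Writing $bw_x=(bw)_x-b_xw$ and using the second formula in \eqref{eq:phi}, we get from \eqref{eq:I}
\[
\|\sigma\|_{-1/2}\leq C\big(X_3+\|F\|_{0,3}+X_2+\|a\|_{1/2}\big)\leq CY .
\]
Recall that $\Re\PP\geq0$ and that $[\langle D\rangle^{1/2},A_b]\pa_x$ is bounded from $H^{1/2}$ to $L^2$. We perform the $H^{1/2}$ energy estimate for $\check a$ and the $H^{-1/2}$ energy estimate for $\pa_*I=\sigma$. Together they give
\[
\sup_t\|a\|_{H^{1/2}}^2\leq C\big(\|a\|_{1/2}+\|I\|_{1/2}\big)(Y+\mathcal R)\leq C(\mathcal R+X_2)(Y+\mathcal R).
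\]
Moreover $\|g\|_{-1/2}\leq C(\mathcal R+X_2)$ by \eqref{eq:a}. Hence $X_1\leq\ve Y+C_\ve(\mathcal R+X_2)$. Using \eqref{eq:goal} for $j=2$ with a smaller value of $\ve$, we obtain it for $j=1$. By \eqref{eq:X3} it then holds for $j=3$.
\end{proof}

\section{Nonlinear estimates}\label{s7}
In this section we prove Theorem \ref{thm:main}.

\subsection{Preliminaries}
Set
\[
Z_s(w)=\|w\|_{s,3}+\|yw_y\|_{s,3},\qquad \ell_L(w)=\sup_t\|\jy^Lw\|_{L^2}+\|w_y\|_{0,L}.
\]
For an integer $s$ and $L\geq4$ we have $Z_s(w)\leq C_s\big(E(\pa_x^sw)+\ell_L(w)\big)$. By \eqref{eq:phi}, for $n\geq1$,
\begin{equation}\label{eq:prod}
[Q(f,g)]_{n,0}\leq C_n[f]_{n+1,0}\big([g]_{n+1,0}+[yg_y]_{n,0}\big).
\end{equation}
We shall need two elementary estimates, both of which lose derivatives in $x$.

\begin{lemma}\label{lem:weight}
Let $\omega^1,\omega^2\in\mathcal W_T$. Suppose that $w=\omega^1-\omega^2$ satisfies $w=\Pi w$, $w(0)=0$ and
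\begin{equation}\label{eq:diff}
w_t+\kappa D^2w-w_{yy}+\Pi\big(\NN(\omega^1)-\NN(\omega^2)\big)=\Pi R,\qquad w_y|_{y=0}=\PP a[w].
\end{equation}
Then, for every $L$,
\[
\ell_L(w)\leq C\big(\|a[w]\|_2+\|w\|_{1,1}+\|R\|_{0,L}\big),
\]
where $C$ depends only on $L$, $\sup_t[\omega^1]_{2,0}$ and $\|\omega^2\|_{2,L}+\|\omega^2_y\|_{1,L+1}$.
\end{lemma}
\begin{proof}
We have $\NN(\omega^1)-\NN(\omega^2)=u^1w_x+v^1w_y+Q(w,\omega^2)$. Take the inner product of \eqref{eq:diff} with $\jy^{2L}w$. The field $(u^1,v^1)$ is divergence free and $|v^1|\leq Cy$, so the transport terms contribute at most $C\|\jy^Lw\|_{L^2}^2$. The boundary term is at most $C\|a[w]\|_{H^2}\|w\|_{L^2}^{1/2}\|w_y\|_{L^2}^{1/2}$. By \eqref{eq:phi}, the norm of $\jy^LQ(w,\omega^2)$ in $L^1(0,T;L^2)$ is at most $C\|w\|_{1,1}$. Gronwall's lemma completes the proof.
\end{proof}

\begin{lemma}\label{lem:heat}
If $f_t+\kappa D^2f-f_{yy}=g$ and $f_y|_{y=0}=\gamma$, then, uniformly in $\kappa\in[0,1]$,
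\begin{multline*}
\sup_t[f]_{n,1}+\big\|[f]_{n,2}+[f_t]_{n,0}\big\|_{L^2_t}\\
\leq C_n\Big([f(0)]_{n+1,1}+\|\gamma(0)\|_{H^{n+1}}+\big\|[g]_{n,0}\big\|_{L^2_t}+\|\gamma\|_{n+2}+\|\gamma_t\|_n\Big).
\end{multline*}
\end{lemma}
\begin{proof}
The function $\tilde f=\jy^n\langle D\rangle^n(f+e^{-y}\gamma)$ satisfies a homogeneous Neumann condition, and a heat equation with bounded lower order coefficients. Take the inner product of this equation with $\tilde f$, $-\tilde f_{yy}$ and $\tilde f_t$.
\end{proof}

\subsection{Stability}
\begin{proposition}\label{prop:stab}
Let $N=\infty$, and let $\omega^1,\omega^2,w,R$ be as in Lemma \ref{lem:weight}. Let $\omega_b=(\omega^1+\omega^2)/2$, and suppose that $b=y+q[\omega_b]$ belongs to $\mathcal C_r$. Then, for an absolute constant $L$,
\[
E(\pa_x^2w)+\ell_L(w)\leq C\|R\|_{3,L},
\]
where $C$ depends only on $r$ and on the norms listed in Lemma \ref{lem:weight}.
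\end{proposition}
\begin{proof}
We have the exact identities
\[
\NN(\omega^1)-\NN(\omega^2)=yw_x+Q(\omega_b,w)+Q(w,\omega_b),\qquad
a\big[\NN(\omega^1)-\NN(\omega^2)\big]=(A_ba[w]+I[w])_x .
\]
Hence $\pa_x^2w$ is a regular solution of \eqref{eq:lin}, with a source $F$ in which $w$ is differentiated at most twice in $x$. By \eqref{eq:phi} and \eqref{eq:mass},
\[
\|F\|_{0,3}\leq C\big(Z_2(w)+\|R\|_{2,3}\big),\qquad \|a[F]\|_{1/2}\leq C\big(\|a[w]\|_{5/2}+\|R\|_{3,1}\big).
\]
Let $X(t)$ denote $E(\pa_x^2w)+\ell_L(w)$, computed on $(0,t)$. Proposition \ref{prop:lin}, with $s=2$ and small $\ve$, and Lemma \ref{lem:weight} give
\[
X(t)\leq C\big(\|a[w]\|_{5/2}+\|w\|_{1,1}+\|R\|_{3,L}\big),
\]
all norms being taken on $(0,t)$. Since $\|w\|_{1,1}\leq CX(t)^{1/2}\|w\|_{0,1}^{1/2}$, it follows that
\[
X(t)^2\leq C\int_0^tX(t')^2dt'+C\|R\|_{3,L}^2 .
\]
We conclude by Gronwall's lemma.
\end{proof}

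\subsection{Proof of Theorem \ref{thm:main}}
{\em Step 1: Approximate solutions.} For $N<\infty$ we look for $\omega=\omega_0+w$, where $w=\Pi w$ and
\begin{equation}\label{eq:gal}
w_t+\kappa D^2w-w_{yy}+\Pi\NN(\omega_0+w)=\Pi\pa_y^2\omega_0,\qquad w_y|_{y=0}=\PP a[w],\qquad w(0)=0 .
\end{equation}
This is \eqref{eq:diff} with $\omega^1=\omega$, $\omega^2=\omega_0$ and $R=\omega_1:=\pa_y^2\omega_0-\NN(\omega_0)$. By Assumption \ref{ass}, $\omega$ satisfies the boundary condition in \eqref{eq:vort}.

All $x$-derivatives are bounded operators on the range of $\Pi$, so \eqref{eq:gal} is a parabolic system in the single space variable $y$. It is solved by the usual iteration, in which the transport field, the term $Q(w,\omega_0)$ and the boundary datum are taken from the previous iterate. The energy estimate in the proof of Lemma \ref{lem:weight} bounds $\ell_L$ along the iteration, for all $L$, on a time interval that does not depend on $L$. Applied to differences, it gives convergence. The solution continues as long as $\|\jy^2w\|_{L^2}$ stays bounded. Parabolic regularity, applied to $w$ and to its difference quotients in time, shows that
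\[
M(T)=\sup_{t\leq T}[w_t]_{8,1}+\big\|[w_t]_{8,2}\big\|_{L^2(0,T)}
\]
is finite and continuous in $T$. Note that $w_t(0)=\Pi\omega_1$.

Let $C_0$ denote the contribution of the initial values to the right-hand side of Lemma \ref{lem:heat}, for $n=8$ and $f=w_t$. It is bounded independently of $N$, and $M(0^+)\leq C_0$. In Steps 2--4 we assume that
\begin{equation}\label{eq:boot}
M(T)\leq C_0+1,
\end{equation}
and we show that $M(T)\leq C_0+1/2$ if $T$ is small. Constants may depend on $r$ and on the data, but not on $N$ or $T$.

{\em Step 2: The flow $u$ belongs to $\mathcal C_{r_1}$.} By \eqref{eq:boot}, $[w]_{8,1}\leq CT$. Solving \eqref{eq:gal} for $w_{yy}$ gives first $[w]_{6,2}\leq C$, and then $[w]_{5,3}\leq C$. By Lemma \ref{lem:D} there exist $r_1$ and $T_1>0$ such that $u=y+q[\omega]\in\mathcal C_{r_1}$ whenever $T\leq T_1$. By Lemma \ref{lem:weight},
\begin{equation}\label{eq:bottom}
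\ell_L(w)\leq C_L\qquad\text{for all }L .
\end{equation}

{\em Step 3: Estimate of the highest derivatives.} The function $\pa_x^sw$ solves \eqref{eq:lin} with $b=u$ and
\[
F=\pa_x^s\pa_y^2\omega_0-u\,\pa_x^{s+1}\omega_0+\omega_y\,\phi[\pa_x^{s+1}\omega_0]-\mathcal K,
\]
where
\[
\mathcal K=\pa_x^s\NN(\omega)-u\,\pa_x^{s+1}\omega+\omega_y\,\phi[\pa_x^{s+1}\omega].
\]
The commutator $\mathcal K$ is a linear combination of the terms $q[\pa_x^i\omega]\,\pa_x^j\omega$ and $\phi[\pa_x^i\omega]\,\pa_x^j\omega_y$, with $i+j=s+1$ and $1\leq i,j\leq s$. Regard $\mathcal Z=\jy^3(\omega,y\omega_y)$ as a function of $x$ with values in $L^2(\R_+)^2$. By \eqref{eq:phi}, Sobolev's embedding and interpolation, at each time,
\[
\|\jy^3\mathcal K\|_{L^2}\leq C_s\|\mathcal Z\|_{H^2}\|\mathcal Z\|_{H^s}.
\]
By \eqref{eq:mass}, $a[\mathcal K]=\pa_x^s(AA_x)-A\pa_x^{s+1}A$, so that $\|a[\mathcal K]\|_{H^{1/2}}\leq C_s\|A\|_{H^2}\|A\|_{H^{s+1/2}}$. Consequently,
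\[
\|F\|_{0,3}\leq C_s\big(1+Z_s(w)\big),\qquad \|a[F]\|_{1/2}\leq C_s\big(1+\|a[w]\|_{s+1/2}\big).
\]
We apply Proposition \ref{prop:lin} with small $\ve$ and use \eqref{eq:bottom}. On every interval $(0,t)\subset(0,T)$ we obtain
\[
\sup_{(0,t)}\|a[w]\|_{H^{s+1/2}}+Z_s(w)\leq C_s\big(1+\|a[w]\|_{s+1/2}\big).
\]
By Gronwall's lemma,
\begin{equation}\label{eq:top}
\sup_t\|A\|_{H^{s+1/2}}+Z_s(\omega)\leq C_s .
\end{equation}
No further restriction on $T$ has been needed here.

{\em Step 4: We improve \eqref{eq:boot}.} Interpolating between \eqref{eq:bottom} and \eqref{eq:top} with $s=22$, we find that $[\omega]_{21,0}+[y\omega_y]_{21,0}$ is bounded in $L^2_t$. Since $[\omega]_{7,0}+[y\omega_y]_{7,0}$ is bounded in $L^\infty_t$, it follows that $[\omega]_{14,0}+[y\omega_y]_{14,0}$ is bounded in $L^4_t$. By \eqref{eq:prod}, $[\NN(\omega)]_{13,0}$ is bounded in $L^2_t$.

Integrating \eqref{eq:gal} in $y$ gives
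\begin{equation}\label{eq:At}
A_t=-(\PP+\kappa D^2)a[w]-\Pi\big(AA_x+I[\omega]_x+\PP a[\omega_0]\big),
\end{equation}
and hence $\|A_t\|_{15}\leq C$. Lemma \ref{lem:heat}, with $f=w$ and $n=13$, now shows that $[w_t]_{13,0}$ is bounded in $L^2_t$. We interpolate between this bound and \eqref{eq:boot}, using
\[
[f]_{12,0}\leq[f]_{8,0}^{1/5}[f]_{13,0}^{4/5},\qquad [f]_{9,1}\leq C[f]_{8,2}^{1/2}[f]_{10,0}^{1/2}.
\]
This yields
\begin{equation}\label{eq:small}
\big\|[w_t]_{12,0}+[w_t]_{9,1}\big\|_{L^2_t}\leq CT^{1/20}.
\end{equation}
In particular $\sup_t[\omega]_{9,1}\leq C$.

The function $f=w_t$ satisfies the hypotheses of Lemma \ref{lem:heat} with
\[
g=-\Pi\big(yf_x+Q(f,\omega)+Q(\omega,f)\big),\qquad \gamma=\PP A_t .
\]
By \eqref{eq:prod}, \eqref{eq:small} and the time derivative of \eqref{eq:At},
\[
\big\|[g]_{8,0}\big\|_{L^2_t}+\|\gamma\|_{10}+\|\gamma_t\|_8\leq CT^{1/20}.
\]
Hence $M(T)\leq C_0+CT^{1/20}$. We fix $T\leq T_1$ so small that $CT^{1/20}\leq1/2$. By continuity, the solution of \eqref{eq:gal} exists on $[0,T]$ and satisfies \eqref{eq:boot}, \eqref{eq:bottom} and \eqref{eq:top} for every $N$. The choice of $T$ has involved only $s=22$ and finitely many values of $L$.

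{\em Step 5: Existence.} Denote the above solution by $\omega^N$. It satisfies \eqref{eq:vort} with the right-hand side
\[
R^N=-\kappa D^2(\omega^N-\omega_0)+(1-\Pi)\big(\NN(\omega^N)-\pa_y^2\omega_0\big).
\]
By \eqref{eq:bottom} and \eqref{eq:top}, $\|R^N\|_{3,L}\to0$ as $N\to\infty$, for every $L$. All the $\omega^N$ are within $CT$ of $\omega_0$ in the norm $[\cdot]_{5,1}$. By Lemma \ref{lem:D}, after decreasing $T$ if necessary, the mean of any two of them defines a flow in a fixed class $\mathcal C_{r_2}$. Proposition \ref{prop:stab} shows that $\omega^N$ is a Cauchy sequence. Its limit inherits the uniform bounds, belongs to $\mathcal W_T$, and solves \eqref{eq:vort}.

{\em Step 6: Uniqueness and stability.} Suppose that another solution in $\mathcal W_T$ coincides with $\omega$ up to some time $t_0<T$. By Lemma \ref{lem:D}, the mean of the two solutions defines a flow in some class $\mathcal C_{r'}$ on a short interval after $t_0$. By Proposition \ref{prop:stab} with $R=0$, the solutions coincide on that interval. This proves uniqueness.

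Finally, let $\delta_0=\omega_0-\tilde\omega_0$. The functions $\omega$ and $\tilde\omega+\delta_0$ have the same initial value, and both satisfy the linear boundary condition in \eqref{eq:vort}. As in Step 5, their mean defines a flow in a fixed class $\mathcal C_{r_2}$. Their difference satisfies \eqref{eq:diff} with $N=\infty$ and
\[
-R=y\pa_x\delta_0+Q(\delta_0,\tilde\omega)+Q(\tilde\omega+\delta_0,\delta_0)-\pa_y^2\delta_0 .
\]
As $\|R\|_{3,L}\leq C\|\jy^{L+1}\delta_0\|_{H^4_xH^2_y}$, the second statement of the theorem follows from Proposition \ref{prop:stab}. \qed

\appendix
\section{Airy functions}
We use the following theorem of Wasow \cite[Section 3]{Wa}, which is also recalled in \cite[Appendix A]{AH}: all the zeros of the entire function $\xi\mapsto\int_\xi^{+\infty}\Ai$ lie in the open sector $|\arg(-\xi)|<\pi/6$.

\begin{lemma}\label{lem:airy}
Let $W_0$ be as in Section \ref{s4}. For $\Re\lambda\geq0$,
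\[
\Lambda^{1/2}|W_0(y)|+|W_0'(y)|\leq Ce^{-\Lambda^{1/2}y/C}.
\]
Moreover, for every $R>0$ there exists $C_R$ such that $|a[W_0]|\geq k^{-2/3}/C_R$ whenever $|\lambda|\leq Rk^{2/3}$.
\end{lemma}
\begin{proof}
By dilation we may assume that $kJ=1$, and then $\Lambda$ is comparable to $1+|\lambda|$. With $\xi=e^{-i\pi/3}\lambda$ we have
\[
W_0(y)=-e^{-i\pi/6}\,\frac{\Ai(\xi+e^{i\pi/6}y)}{\Ai'(\xi)},\qquad
a[W_0]=-\frac{e^{-i\pi/3}}{\Ai'(\xi)}\int_\xi^{+\infty}\Ai .
\]
Here $\xi$ lies in the closed sector $-5\pi/6\leq\arg\xi\leq\pi/6$. This sector contains no zero of $\Ai$ or $\Ai'$ and, by Wasow's theorem, no zero of the integral. The lower bound follows by compactness.

Next, $-W_0'(y)/W_0(y)=G(\lambda+iy)$, where $G(\zeta)=-e^{i\pi/6}(\Ai'/\Ai)(e^{-i\pi/3}\zeta)$. The asymptotic expansion of $\Ai$ gives $G(\zeta)\sim\zeta^{1/2}$ as $|\zeta|\to\infty$ in $\Re\zeta\geq0$. The identity
\[
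|W_0(y)|^2\,\Re G(\lambda+iy)=\int_y^\infty\big(|W_0'|^2+\Re\lambda\,|W_0|^2\big)
\]
shows that $\Re G>0$ in this closed half-plane. Hence both $\Re G$ and $|G|$ are comparable to $(1+|\zeta|)^{1/2}$. It remains to note that $W_0(0)=1/G(\lambda)$ and that
\[
\int_0^y(1+|\lambda+it|)^{1/2}dt\geq\frac1C(1+|\lambda|)^{1/2}y .\qedhere
\]
\end{proof}

\end{document}
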